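\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Div}{\mathrm{div}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\qed}{\hfill$\Box$}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\title{Second derivatives estimate for the 3D Navier--Stokes equation with nonlinear viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract:} We consider three-dimensional incompressible fluids whose viscous stress is a monotone function of the strain with growth $p-1$, where $9/5<p<3$. We prove space-time estimates on second derivatives which are linear in the energy and hold up to a possible blow-up time. They reach the limiting exponent allowed by scaling, in a strong Lebesgue norm. In particular, shear thinning fluids in this range have global weak solutions with integrable second derivatives. The proof rescales the solution along its trajectories. It uses no heat kernel and no maximum principle, and it does not need the Hessian of the pressure to be integrable.

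\section{Introduction}

We study, on the torus $\T^3=\R^3/\mathbb{Z}^3$, the system
\begin{equation}\label{NS}
\dt u+\Div(u\otimes u)+\nabla P-\Div S(Du)=0,\qquad \Div u=0,
\end{equation}
where $Du$ is the symmetric part of $\nabla u$. The stress $S$ maps symmetric matrices to symmetric matrices, and $S(0)=0$. We assume that, for some $0\le\kappa\le1$ and $\nu>0$,
\begin{equation}\label{hyp}
\begin{array}{l}
(S(A)-S(B)):(A-B)\ge\nu(\kappa+|A|+|B|)^{p-2}|A-B|^2,\\[1mm]
|S(A)-S(B)|\le\nu^{-1}(\kappa+|A|+|B|)^{p-2}|A-B|.
\end{array}
\end{equation}
This includes the power laws $S(A)=|A|^{p-2}A$, the Carreau laws, and the models of Ladyzhenskaya \cite{Lady}. The Navier--Stokes equation is the linear case. Second derivatives are measured through
$$V(A)=(\kappa+|A|)^{(p-2)/2}A.$$
A solution is called \emph{strong} on $(0,T)$ if, on each compact subinterval, $u\in L^\infty(W^{1,2})$ and $V(Du)\in L^2(W^{1,2})$. Such a solution may blow up at $0$ and at $T$. Our result is the following.

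\begin{theo}\label{main}
Let $9/5<p<3$. There is a constant $C=C(p,\nu)$ with the following properties.

(a) If $u$ is a strong solution of (\ref{NS}) on $(0,T)$ with $\|u(t)\|_{L^2}^2\le E$ for all $t$, then for $0<t_0<\min(1,T)$,
\begin{equation}\label{est}
\mathop{\rm ess\,sup}_{t_0<t<T}\int_{\T^3}|\nabla u|^{p-1}\,dx
+\int_{t_0}^T\!\!\int_{\T^3}|\nabla V(Du)|^{2p/3}\,dx\,dt\le C\,(E+Tt_0^{-p}).
\end{equation}

(b) For every divergence free $u^0\in L^2(\T^3)$, there is a global weak solution with initial value $u^0$ which satisfies the energy inequality, and satisfies (\ref{est}) with $E=\|u^0\|^2_{L^2}$ for all such $t_0,T$.
\end{theo}

Applying H\"older's inequality to difference quotients, we deduce that on $(t_0,T)\times\T^3$
$$
\nabla^2u\in L^{2p/(5-p)}\quad\mbox{if }p\le2,\qquad\qquad
\nabla S(Du)\in L^{2p/(p+1)}\quad\mbox{if }p\ge2.
$$
The first exponent is always larger than $9/8$. In the second case $\dt u$ and $\nabla P$ are integrable functions, and (\ref{NS}) holds almost everywhere.

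For the power law, (\ref{NS}) is invariant under
\begin{equation}\label{scaling}
u\mapsto r^{\beta-1}u(r^\beta t,rx),\qquad \beta=\frac{2}{3-p}.
\end{equation}
The exponents in (\ref{est}) are those for which both terms scale like the dissipation $\iint|Du|^p$.

For linear $S$, estimates of this kind go back to Constantin \cite{Con}. He obtained the $L^\infty(L^1)$ bound on the vorticity, and $\nabla^2u\in L^s$ for $s<4/3$. Lions \cite{Lions} reached $L^{4/3,\infty}$. Vasseur \cite{Vas} introduced the blow-up along trajectories and bounded derivatives of every order. His method was refined in \cite{CV}, in \cite{VY}, which gives $\nabla^2u\in L^{4/3,s}_{\rm loc}$ for $s>4/3$, and in \cite{Yang1,Yang2}. The last paper also contains weak type bounds at fixed times. For linear $S$, Theorem \ref{main} gives $L^{4/3}$. Our concern here is the nonlinear case.

For nonlinear $S$, weak solutions exist when $p>6/5$ \cite{DRW}. The regularity theory in \cite{MNRR} rests on the enstrophy of the whole flow. For $p\ge11/5$ it gives strong solutions, through Gronwall's lemma. For $9/5<p<11/5$ it gives fractional differentiability, and it controls second derivatives with a time exponent which is $2/3$ at $p=2$ and smaller for $p<2$. To our knowledge, integrable second derivatives were not known for any nonlinear stress with $p\le2$, and (\ref{est}) was not known for any nonlinear stress in the range of the theorem. See \cite{GZ} for partial regularity in a related model.

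The Newtonian proofs do not carry over. The modulus of the vorticity is no longer a subsolution of a scalar equation, and the viscous stress now contributes to the pressure. The main obstacle appears when $p<2$. The works \cite{Vas,CV} use that $\nabla^2P$ is integrable, because $|\nabla u|^2$ is. For $p<2$ the energy gives no such bound.

We keep from \cite{Vas} the moving frames and the use of incompressibility to count the bad points. The new ingredient is Lemma \ref{stop}. It estimates the mollified Hessian of the convective pressure only at points where the oscillation of the velocity is controlled at all larger scales. Along a trajectory this is enough, because the Hessian and the oscillation can then be bounded together by a continuity argument. The local study is a compactness argument in the spirit of \cite{CKN,Lin}.

We should say what is not proved. The question raised in \cite{Vas}, of extending the estimates below one derivative and so approaching the energy equality, is not answered here. Part (b) concerns the solutions we construct, not all weak solutions. The condition $p>9/5$ is needed to bound the flux of kinetic energy by the dissipation.

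Section 2 contains the notation and the pressure lemma. Section 3 defines the moving frames and counts the bad points. Section 4 treats a good point, and Section 5 proves the theorem.

\section{Preliminaries and notations}

Periodic functions are viewed as functions on $\R^3$. We write $\av{f}_B$ for the average of $f$ on $B$, and $Q_\rho=(-\rho,\rho)\times B_\rho$. We fix a radial $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$ and $\int\phi=1$, and set $\phi_R=R^{-3}\phi(\cdot/R)$. A radius is \emph{dyadic} if it is an integer power of $2$. Constants depend only on $p$ and $\nu$ unless we say otherwise.

We recall from \cite{DE} that
\begin{equation}\label{V}
|V(A)-V(B)|^2\simeq(\kappa+|A|+|B|)^{p-2}|A-B|^2 .
\end{equation}
If $|A-B|\ge\eta(1+|A|)$, the right side is comparable to $|A-B|^p$. Hence, for every $\eta>0$,
\begin{equation}\label{Vinv}
|A-B|\le\eta(1+|A|)+C_\eta|V(A)-V(B)|^{2/p}.
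\end{equation}
We use Korn's inequality freely, and also the following \emph{iteration lemma} \cite[Lemma 6.1]{Giusti}. Let $\Phi\ge0$ be bounded on $[\rho_0,\rho_1]$, and suppose that $\Phi(\rho)\le\frac12\Phi(\rho')+A+B(\rho'-\rho)^{-l}$ whenever $\rho<\rho'$. Then $\Phi(\rho_0)\le C_l(A+B(\rho_1-\rho_0)^{-l})$.

We work with the more general system
\begin{equation}\label{NSa}
\dt u+a(t)\,u\cdot\nabla u+\nabla P-\Div S(Du)=0,\qquad\Div u=0,
\end{equation}
where $0\le a\le1$ is measurable. H\"older's and Sobolev's inequalities give
\begin{equation}\label{L3}
\int_B|Du|^{p+4/3}\le\|Du\|_{L^2(B)}^{4/3}\|Du\|_{L^{3p}(B)}^p
\le C_B\|Du\|_{L^2(B)}^{4/3}\bigl(1+\|V(Du)\|^2_{W^{1,2}(B)}\bigr).
\end{equation}
Since $p+4/3>3$, a strong solution has $\nabla u\in L^3_{\rm loc}$. It is therefore continuous in time with values in $L^2$, and it satisfies the global and local energy identities.

The next lemma provides approximate solutions which keep the Galilean structure. This way of truncating the equation is taken from \cite{CRK}.

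\begin{lemm}\label{exist}
There is $b=b(p)>0$ such that, for every $n\ge0$ and every divergence free $u^0\in W^{1,2}(\T^3)$, the system (\ref{NSa}) with
$$a(t)=\min\{1,\ n(1+\|Du(t)\|_{L^p})^{-b}\}$$
has a global solution with initial value $u^0$ which is strong up to $t=0$.
\end{lemm}

\noindent{\bf Proof.} We use Fourier--Galerkin approximations $u_j$. Difference quotients, (\ref{hyp}) and (\ref{V}) show that $\int S(Du_j):D(-\Delta u_j)\ge c\int|\nabla V(Du_j)|^2$. Let $\gamma=3(3-p)/2$, so that $\gamma<p$. Then, for a suitable $b$,
$$
\|\nabla u_j\|_{L^3}^3\le C\|Du_j\|_{L^p}^{3-\gamma}\|Du_j\|_{L^{3p}}^{\gamma}
\le\frac c2\|\nabla V(Du_j)\|_{L^2}^2+C(1+\|Du_j\|_{L^p})^b.
$$
Testing with $-\Delta u_j$ gives
$$\frac{d}{dt}\|\nabla u_j\|_{L^2}^2+c\|\nabla V(Du_j)\|^2_{L^2}\le Cn.$$
By the Aubin--Lions lemma, a subsequence converges in $L^2_{t,x}$. By (\ref{Vinv}), the $Du_j$ are equicontinuous in $L^p_{t,x}$ under space translations, so they converge in $L^p_{t,x}$. We may then pass to the limit in $S(Du_j)$ and in $a$.\qed

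\medskip
We now fix
$$q=\max\{9/5,\ p-2/5,\ 3(p-1)/2\}<p.$$
At a given time, for a divergence free periodic field $u$, we set
$$
m_R(x)=R^{-1}\av{|u-\av{u}_{B_R(x)}|^2}_{B_R(x)}^{1/2},\qquad
g_R(x)=\av{|\nabla u|^q}_{B_R(x)}^{1/q},
$$
$$
N_r=\sup_{R\ge r}m_R,\qquad G_r=\sup_{R\ge r}g_R,\qquad F=\sup_{R>0}g_R.
$$
The maximal theorem gives $\|F\|_{L^p}\le C\|\nabla u\|_{L^p}$. The Sobolev--Poincar\'e inequality $W^{1,9/5}\subset L^{9/2}$ and interpolation give
\begin{equation}\label{GN}
m_R\le Cg_R,\qquad
R^{-1}\av{|u-\av{u}_{B_R(x)}|^3}_{B_R(x)}^{1/3}\le Cm_R^{2/5}g_R^{3/5}.
\end{equation}
We will often use that $m_\sigma(y)\le(R/\sigma)^{5/2}m_R(x)$ when $B_\sigma(y)\subset B_R(x)$, and the similar inequality for $g$.

Let $\Gamma$ be the fundamental solution of $\Delta$. By the mean value property, $\Gamma-\Gamma*\phi_R$ is supported in $\overline{B_R}$. So, if $\Delta P=\Div\Div A$, then
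\begin{equation}\label{loc}
P-P*\phi_R=T_RA,\qquad T_RA=\partial_i\partial_j(\Gamma-\Gamma*\phi_R)*A_{ij}.
\end{equation}
The operator $T_R$ only involves values of $A$ within distance $R$. It is bounded on $L^s$ for $1<s<\infty$, uniformly in $R$. Likewise, $\Psi_R=\Gamma*(\phi_R-\phi_{2R})$ is smooth and supported in $\overline{B_{2R}}$, with $|\nabla^j\Psi_R|\le C_jR^{-1-j}$. For periodic $P$, dyadic $R$ and $j\ge1$,
\begin{equation}\label{far}
\nabla^j(P*\phi_R)=\sum_{R'\ge R\ {\rm dyadic}}\nabla^j\Psi_{R'}*\Delta P.
\end{equation}

The pressure in (\ref{NSa}) is $P=P_S+aP_c$, where
$$\Delta P_S=\Div\Div S(Du),\qquad \Delta P_c=-\Div\Div(u\otimes u).$$
The last expression does not change when a constant is subtracted from $u$. Hence
\begin{equation}\label{incr}
|\nabla^j\Psi_R*\Delta P_c|\le C_jR^{2-j}m_{2R}^2 .
\end{equation}
For dyadic $r$ we define
$$\Pi_r=\sup_{R\ge r\ {\rm dyadic}}|\nabla^2(P_c*\phi_R)|.$$
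Let $R\ge r$ be dyadic and $|y-x|\le10R$. Using (\ref{far}) with $j=2$ for $P_S$, and with $j=3$ for $P_c$, we get
\begin{equation}\label{hess}
\begin{array}{l}
|\nabla^2(P_S*\phi_R)(y)|\le CR^{-2}(1+G_r(x))^{p-1},\\[1mm]
|\nabla^2(P_c*\phi_R)(y)|\le\Pi_r(x)+CN_r(x)^2.
\end{array}
\end{equation}

For $j=2$ the bounds (\ref{incr}) cannot be summed over the scales, so $\Pi_r$ is not controlled pointwise by $N_r^2$. The following lemma is the substitute. Its proof combines two classical tools, Lipschitz truncation \cite{AF} and the Marcinkiewicz integral \cite{Stein}.

\begin{lemm}\label{stop}
There are constants $C_1,C$ such that, for every dyadic $r\le1$ and every $\mu>0$,
$$
\int_{\T^3}(\Pi_r-C_1\mu^2)_+\one_{\{N_r\le\mu\}}\,dx\le C\mu^{-2}\int_{\T^3}\min(F,\mu)^4\,dx.
$$
\end{lemm}

\noindent{\bf Proof.} We may assume that the closed set $Z=\{N_r\le\mu\}$ is not empty. Let $d$ be the distance to $Z$, and put
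$$\rho=r+d,\qquad U(y)=(u*\phi_{\rho(y)})(y),\qquad w=u-U.$$
The ball $B_{4\rho(y)}(y)$ lies in a ball of radius $5\rho(y)$ centered in $Z$. Thus $m_{4\rho(y)}(y)\le C\mu$. As $\rho$ is $1$-Lipschitz, it follows that
$$
|\nabla U|\le C\min(F,\mu),\qquad\av{|w|^2}_{B_{\rho(y)/2}(y)}\le C\mu^2\rho(y)^2.
$$
Take $x\in Z$ and $R\ge r$. Then $\rho\le5R$ on $B_{4R}(x)$. We cover $B_{2R}(x)$ by balls $B_{\rho(y)/2}(y)$ with bounded overlap, and obtain
\begin{equation}\label{w}
\int_{B_{2R}(x)}(\mu R|w|+|w|^2)\le C\mu^2R\int_{B_{4R}(x)}\rho .
\end{equation}

Let $W=U-U(x)$, so that $|W|\le C\mu R$ on $B_{2R}(x)$. In the sense of distributions,
$$
\Div\Div(W\otimes W)=f+2\,\Div(W\Div U),\qquad f=\partial_iU_j\partial_jU_i-(\Div U)^2.
$$
Moreover $\Div U=-\Div w$, and $W_i\Div w=\partial_j(W_iw_j)-w\cdot\nabla W_i$. Since $u-U(x)=W+w$, we find on $B_{2R}(x)$ that
$$
\Delta P_c+f=\Div\Div A_1+\Div A_2,\qquad |A_1|+R|A_2|\le C(\mu R|w|+|w|^2).
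$$
Together with (\ref{w}), this yields
$$
|\nabla^2\Psi_R*(\Delta P_c+f)(x)|\le C\mu^2R^{-4}\int_{B_{4R}(x)}(r+d).
$$
The function $f$ does not depend on $x$ or $R$. We sum over dyadic $R\ge r$ and use (\ref{far}). On $Z$ this gives
$$
\Pi_r\le C\mu^2(1+J)+CH,\qquad J(x)=\int_{\R^3}\frac{d(y)}{|x-y|^4}\,dy,
$$
where $H$ is the maximal function of $\nabla^2\Delta^{-1}(f-\av{f}_{\T^3})$.

We have $H\le\mu^2+\mu^{-2}H^2$, and $\int H^2\le C\int f^2\le C\int\min(F,\mu)^4$. Next, $\int_Z|x-y|^{-4}dx\le C/d(y)$ for $y\notin Z$. Hence $\int_{Z\cap\T^3}J\le C|\T^3\setminus Z|$. Finally, $F\ge c\mu$ outside $Z$ by (\ref{GN}). The lemma follows.\qed

\section{Blow-up along the trajectories}

Let $u$ be a strong solution of (\ref{NSa}). The construction involves a large number $K$, a small dyadic number $\theta$ and a small number $\eps$. They are fixed in this order in Section 4, and depend only on $p$ and $\nu$. For $k\ge0$ we set
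$$
r_k=\theta^k,\qquad\lambda_k=(\eps r_k^{-2})^{1/(3-p)},\qquad\tau_k=\eps/\lambda_k.
$$
We only use indices $k$ with $\lambda_k\ge1$. Note that $\lambda_{k+1}=\theta^{-\beta}\lambda_k$. As in \cite{Vas}, we follow the flow of the mollified velocity:
$$
\frac{d}{dt'}X_k(t';t,x)=a(t')\,(u*\phi_{r_k})(t',X_k(t';t,x)),\qquad X_k(t;t,x)=x.
$$
This flow preserves volume. Given $(t,x)$, the \emph{frame of level $k$} is the system of coordinates $(s,y)$ in which
$$
\tilde u(s,y)=\frac1{r_k\lambda_k}\,u\bigl(t+\tau_ks,\ X_k(t+\tau_ks;t,x)+r_ky\bigr),\qquad|s|<10.
$$
We assume that the times involved lie in the interval of existence. Since $\tau_k\lambda_k=\eps$ and $\tau_k\lambda_k^{p-2}=r_k^2$, we have
\begin{equation}\label{frame}
\partial_s\tilde u+\eps a\,(\tilde u-c(s))\cdot\nabla\tilde u+\nabla(\tilde P_S+\eps a\tilde P_c)-\Div\tilde S(D\tilde u)=0,
\end{equation}
where $c(s)=(\tilde u*\phi)(s,0)$. The stress $\tilde S(A)=\lambda_k^{1-p}S(\lambda_kA)$ satisfies (\ref{hyp}) with the same $\nu$, and with $\kappa/\lambda_k$ in place of $\kappa$.

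Let $G(s)$, $N(s)$, $\Pi(s)$ be the quantities $G_1$, $N_1$, $\Pi_1$ of $\tilde u(s)$ at $y=0$. They are the values of $G_{r_k}/\lambda_k$, $N_{r_k}/\lambda_k$, $\Pi_{r_k}/\lambda_k^2$ along the trajectory. We call $(t,x)$ \emph{good at level $k$} if
\begin{equation}\label{good}
\int_{-10}^{10}G^q\,ds\le1\qquad\mbox{and}\qquad
\int_{-10}^{10}\Pi\,\one_{\{N\le K\}}\,ds\le L:=20C_1K^2+1.
\end{equation}
Let $\BB_k(t)\subset\T^3$ be the set of $x$ for which $(t,x)$ is not good at level $k$.

\begin{lemm}\label{count}
There are functions $W_k\ge0$, with $\sum_k\lambda_k^pW_k\le CF^p$, such that
$$
|\BB_k(t)|\le\frac C{\tau_k}\int_{t-10\tau_k}^{t+10\tau_k}\int_{\T^3}W_k\,dx\,dt'.
$$
Here $C$ also depends on $K$ and $\theta$.
\end{lemm}

\noindent{\bf Proof.} Let
$$
W_k=(F/\lambda_k)^q\one_{\{F^q>\lambda_k^q/40\}}+\min(F/\lambda_k,K)^4.
$$
Since $q<p<4$, summing two geometric series gives the bound on $\sum\lambda_k^pW_k$.

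If the first condition in (\ref{good}) fails, then the integral in $s$ of $W_k$ along the trajectory exceeds $1/2$. If the second fails, then
$$\int_{-10}^{10}(\Pi-C_1K^2)_+\one_{\{N\le K\}}\,ds>1.$$
We integrate these inequalities in $x$ and use that $X_k$ preserves volume. In the second case we conclude by Lemma \ref{stop} with $\mu=K\lambda_k$.\qed

\section{Local study}

The aim of this section is to prove the following.

\begin{prop}\label{local}
The numbers $K,\theta,\eps$ can be chosen so that the following holds in the frame of level $k$ of any point which is good at that level.

(i) A trajectory of $X_k$, $X_{k+1}$ or $X_{k+2}$ which meets $Q_6$ moves by less than $1/4$ during $-9<s<9$.

(ii) Every point of $Q_5$ is good at level $k+1$.

(iii) With $\tilde V$ the function associated with $\kappa/\lambda_k$,
$$
\sup_{|s|<3}\int_{B_3}|\nabla\tilde u|^2\,dy+\int_{Q_3}|\nabla\tilde V(D\tilde u)|^2\,dy\,ds\le C.
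$$
\end{prop}

We need a local estimate on second derivatives. It will be used twice, first for a limit problem without convection and then for the solution itself.

\begin{lemm}\label{second}
Let $R\in\{3,6\}$ and $M\ge1$. Let $v$ be divergence free and solve
$$\partial_sv+\alpha(s)\,v\cdot\nabla v+\nabla\pi-\Div S(Dv)=0\qquad\mbox{in }Q_{R+1},$$
where $|\alpha|\le\eps\le1$ and
\begin{equation}\label{M}
\|v\|_{L^\infty(L^2)}+\|\nabla v\|_{L^p}+\|v\|_{L^3}+\|\pi\|_{L^1}\le M.
\end{equation}
Suppose that one of the following holds.

(A) $\alpha=0$.

(B) $\nabla v\in L^\infty(L^2)\cap L^3$ and $\nabla V(Dv)\in L^2$. The number $\eps$ is small, depending on $M$. For $|s|<R+1$, every ball $B_\sigma(y)\subset B_{R+1}$ with $\sigma\le1$ satisfies $m_\sigma(s,y)\le M\sigma^{-\beta}$.

Then
$$\|\nabla v\|_{L^\infty(-R,R;L^2(B_R))}+\|\nabla V(Dv)\|_{L^2(Q_R)}+\|\nabla v\|_{L^3(Q_R)}\le C(M).$$
\end{lemm}

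\noindent{\bf Proof.} In this proof $C$ depends on $M$, and $l$ denotes exponents depending on $p$. Set
$$
\Phi(\rho)=\sup_{|s|<\rho}\int_{B_\rho}|\nabla v|^2+\int_{Q_\rho}|\nabla V(Dv)|^2,\qquad I(\rho)=\int_{Q_\rho}|\nabla v|^3.
$$
We first show that, for $R\le\rho_0<\rho_1\le R+1$,
\begin{equation}\label{Phi}
\Phi(\rho_0)\le C\eps I(\rho_1)+C(\rho_1-\rho_0)^{-l}.
\end{equation}
In case (A) the term containing $I$ is absent, here and below.

Let $\delta$ be a difference quotient in a coordinate direction, with step $|h|<(\rho_1-\rho_0)/4$. Put $z=\delta v$, and let $v^h$ be the translate of $v$. Define $\Phi_h$ as $\Phi$, with $\delta$ in place of $\nabla$. It is finite, and $\|z\|_{L^p}\le C$.

Take $\rho_0\le\rho<\rho+2\sigma\le(\rho_0+\rho_1)/2$, and write $Y=1+\Phi_h(\rho+2\sigma)$. Let $\psi$ be a standard cut-off between $Q_\rho$ and $Q_{\rho+\sigma}$. By (\ref{loc}),
$$\pi=T_\sigma S(Dv)-\alpha T_\sigma(v\otimes v)+\pi*\phi_\sigma.$$
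We apply $\delta$ to the equation and test with $\psi^2z$. The above form of $\pi$ allows us to justify this by mollification in space. By (\ref{hyp}) and (\ref{V}), $\Phi_h(\rho)$ is bounded by a constant times the sum of the following four terms.

\emph{The viscous flux.} This is $\int\delta\Sigma:(z\otimes\nabla\psi^2)$, where $\Sigma=S(Dv)-(T_\sigma S(Dv))\,{\rm Id}$. If $p\ge2$, then
$$|\delta S(Dv)|\le C(1+|Dv|+|Dv^h|)^{p/2-1}|\delta V(Dv)|.$$
Hence $\|\delta\Sigma\|_{L^{p'}(Q_{\rho+\sigma})}\le CY^{1/2}$, and the term is at most $C\sigma^{-1}Y^{1/2}$. If $p<2$, then
$$|Dz|\le C(1+|Dv|+|Dv^h|)^{1-p/2}|\delta V(Dv)|,$$
so $\|Dz\|_{L^p(Q_{\rho+2\sigma})}\le CY^{1/2}$. We move $\delta$ onto $z\otimes\nabla\psi^2$, and use $\|\Sigma\|_{L^{p'}}\le C$ and Korn's inequality. The term is then at most $C\sigma^{-2}Y^{1/2}$.

\emph{The time cut-off.} This is at most $C\sigma^{-1}\|z\|^2_{L^2(Q_{\rho+\sigma})}$. If $p\ge2$, it is at most $C\sigma^{-1}$. If $p<2$, the embedding $L^\infty(L^2)\cap L^p(W^{1,p})\subset L^{5p/3}$ and Korn's inequality give
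$$\|z\|_{L^{5p/3}(Q_{\rho+\sigma})}\le C\sigma^{-1}Y^{1/2}.$$
Since $p<2<5p/3$, interpolation with $L^p$ bounds the term by $C\sigma^{-3}Y^\vartheta$, for some $\vartheta<1$.

\emph{The smooth pressure.} This is $\int\delta(\pi*\phi_\sigma)\,z\cdot\nabla\psi^2$. Moving $\delta$ off $z$, we bound it by $C\sigma^{-l}\|\pi\|_{L^1}\|v\|_{L^\infty(L^2)}$.

\emph{The convection.} We have $\delta(v\cdot\nabla v)=v\cdot\nabla z+z\cdot\nabla v^h$, and $\|\delta(v\otimes v)\|_{L^{3/2}}\le CI(\rho_1)^{1/3}$. So the convective term and its pressure contribute at most
$$C\eps I(\rho_1)+C\eps\sigma^{-1}I(\rho_1)^{2/3}\le C\eps I(\rho_1)+C\sigma^{-3}.$$

By Young's inequality,
$$\Phi_h(\rho)\le\tfrac12\Phi_h(\rho+2\sigma)+C\eps I(\rho_1)+C\sigma^{-l}.$$
We apply the iteration lemma and let $h\to0$. This proves (\ref{Phi}). In case (A), the lemma now follows from (\ref{L3}) and Korn's inequality.

In case (B), we claim that
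\begin{equation}\label{I}
I(\rho)\le C\Phi(\rho+\sigma)+C\sigma^{-l}\qquad\mbox{for }R\le\rho<\rho+\sigma\le R+1.
\end{equation}
Fix a time and a ball $B=B_\ell(y)$, with $y\in B_\rho$ and $\ell\le\sigma$. Put $Z_\ell=\ell^2\av{|\nabla V(Dv)|^2}_B$, and define the matrix $A$ by $V(A)=\av{V(Dv)}_B$. We have $|Dv*\phi_\ell(y)|\le Cm_\ell(y)$. So (\ref{Vinv}) with $\eta=1/2$ and Poincar\'e's inequality give
$$|A|\le Cm_\ell(y)+\tfrac12(1+|A|)+CZ_\ell^{1/p}.$$
Using (\ref{Vinv}) again, and the Sobolev--Poincar\'e inequality in $L^{6/p}$, we obtain
$$\av{|Dv|^3}_B^{1/3}\le C(\ell^{-\beta}+Z_\ell^{1/p}).$$
If $Z_\sigma\le\sigma^{-\beta p}$, choose $\ell=\sigma$. Otherwise, for almost every $y$, continuity provides $\ell<\sigma$ with $Z_\ell=\ell^{-\beta p}$. In both cases $\int_B|Dv|^3\le C\ell^{3-3\beta}$. In the second case, since $\beta(3-p)=2$,
$$\ell^{3-3\beta}=\ell^{1-\beta p}=C\int_B|\nabla V(Dv)|^2.$$
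Besicovitch's theorem gives a subfamily with bounded overlap which covers almost all of $B_\rho$. At most $C\sigma^{-3}$ of its balls have radius $\sigma$. We sum, use Korn's inequality and integrate in time. This proves (\ref{I}).

From (\ref{Phi}) and (\ref{I}), we get $\Phi(\rho)\le C\eps\Phi(\rho')+C(\rho'-\rho)^{-l}$ for $\rho<\rho'$. If $C\eps\le1/2$, the iteration lemma bounds $\Phi(R+1/2)$. Then (\ref{I}) bounds $I(R)$.\qed

\medskip
\noindent{\bf Proof of Proposition \ref{local}.} We work in the frame and drop the tildes. We put $v=u-c(s)$.

\medskip
\noindent{\bf Step 1: Control of the oscillation at all large scales.} Fix $\zeta\in C_c^\infty(B_2)$, with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. For dyadic $R\ge1$, let $\zeta_R=\zeta(\cdot/R)$, and let $\bar u_R(s)$ be the mean of $u$ with weight $\zeta_R$. Set
$$w=u-\bar u_R,\qquad e_R=R^{-5}\int\zeta_R|w|^2.$$
Then $\sup_Re_R\simeq N^2$. Telescoping the means gives $|\bar u_R-c|\le CRN$. Since $\int\zeta_Rw=0$, the local energy identity reads
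$$
\frac{R^5}2\,e_R'+\int\zeta_R\,S(Du):Du
=\int\Bigl[\frac{\eps a}2|w|^2v-S(Du)w\Bigr]\cdot\nabla\zeta_R-\int\zeta_R\,w\cdot\nabla P,
$$
where $P=P_S+\eps aP_c$. We write
$$P=T_R(S(Du)-\eps a\,w\otimes w)+P*\phi_R,$$
and integrate the first part by parts. By (\ref{GN}), and because $q\ge3(p-1)/2$,
$$
\av{|w|^3}_{B_{3R}}^{1/3}\le CRN^{2/5}G^{3/5},\qquad
\av{|S(Du)|^{3/2}}_{B_{3R}}^{2/3}\le C(1+G)^{p-1}.
$$
These two bounds control every term except the one with $P*\phi_R$. In that term we may subtract the constant $\nabla(P*\phi_R)(0)$, again because $\int\zeta_Rw=0$, and then use (\ref{hess}). Recalling that $N\le CG$, we arrive at
\begin{equation}\label{ode}
e_R'+2R^{-5}\int\zeta_R\,S(Du):Du\le CN^{2/5}(1+G)^{p-2/5}+C\eps\,(N^{6/5}G^{9/5}+N\Pi).
\end{equation}

By (\ref{good}) there is $s_0\in(-10,-9)$ with $G(s_0)\le1$, and so $N(s_0)\le C$. The function $N$ is continuous. Take $K>N(s_0)$, and suppose that $N$ reaches the value $K$ at a first time $s_1>s_0$. On $(s_0,s_1)$ the indicator in (\ref{good}) equals $1$. The powers of $G$ in (\ref{ode}) are at most $q$. Integrating (\ref{ode}) and taking the supremum in $R$, we get
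$$K^2\le C(1+K^{2/5})+C\eps\,(K^{6/5}+KL).$$
We fix $K$ so large that $C(1+K^{2/5})<K^2/2$. This fixes $L$. For small $\eps$ we have a contradiction. Therefore
\begin{equation}\label{NK}
N(s)\le K\quad\mbox{for }|s|<9,\qquad\qquad\int_{-9}^9\Pi\,ds\le L.
\end{equation}
From now on constants may depend on $K$. By (\ref{GN}), by (\ref{ode}) with $R=16$, and by Korn's inequality, $v$ is bounded in $L^\infty(L^2)\cap L^3\cap L^p(W^{1,p})$ on $Q_9$.

In the frame, a trajectory of $X_{k+j}$ solves $\dot y=\eps a\,(v*\phi_{\theta^j})(s,y)$. For $j\le2$ and $|y|\le7$, its speed is at most $C\eps\theta^{-3}$. So (i) holds once $\eps$ is small in terms of $\theta$.

\medskip
\noindent{\bf Step 2: The pressure in the frame.} The field $v$ solves the equation of Lemma \ref{second}, with $\alpha=\eps a$ and
$$
\pi=T_1(S(Dv)-\alpha\,v\otimes v)+H,\qquad H=P*\phi-(P*\phi)(s,0)+c'(s)\cdot y.
$$
We convolve the equation with $\phi$ at $y=0$, where $v*\phi$ vanishes. This gives
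$$\nabla H(s,0)=\bigl(\Div(S(Dv)-\alpha\,v\otimes v)*\phi\bigr)(s,0).$$
With (\ref{hess}) and (\ref{NK}), it follows that
$$\|H(s)\|_{L^\infty(B_8)}\le C(1+G)^{p-1}+C\eps(1+\Pi).$$
Hence, on $Q_8$, the pressure $\pi$ is the sum of
\begin{itemize}
\item a function bounded in $L^{p'}+L^{3/2}(L^\infty)$, and
\item a function of size $O(\eps)$ in $L^{3/2}+L^1(L^\infty)$.
\end{itemize}
In particular, (\ref{M}) holds on $Q_8$ with a constant independent of $\theta$ and $\eps$.

\medskip
\noindent{\bf Step 3: Approximation by a flow without convection.} We claim that there is a constant $C_2$ with the following property. For every $\eta>0$, if $\eps$ is small enough, there is a field $\hat v$ with
\begin{equation}\label{approx}
\|\nabla\hat v\|_{L^3(Q_6)}\le C_2,\qquad
\|v-\hat v\|_{L^2(Q_6)}+\|\nabla v-\nabla\hat v\|_{L^q(Q_6)}\le\eta.
\end{equation}

Consider any sequence of frames as above, with $\eps_j\to0$, stresses $S_j$ and velocities $v_j$. It suffices to find a subsequence which converges in these norms to a field with a universal $L^3$ bound on its gradient.

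By (\ref{hyp}) we may assume that $\kappa_j$ converges, and that $S_j\to\hat S$ locally uniformly, where $\hat S$ satisfies (\ref{hyp}). By Step 2, $\partial_sv_j$ is bounded in $L^1(W^{-1,3/2})$ on $Q_8$. By \cite[Corollary 4]{Simon} and the bounds of Step 1, a subsequence converges to some $\hat v$ in $L^p(Q_8)$ and in $L^3(L^2)$. We may also assume that $S_j(Dv_j)\rightharpoonup\Sigma$ in $L^{p'}$, and that the bounded part of $\pi_j$ converges weakly to some $\hat\pi\in L^{p'}+L^{3/2}(L^2)$. Then
$$\partial_s\hat v+\nabla\hat\pi=\Div\Sigma.$$
Mollification in space shows that $\hat v$ satisfies the local energy identity for this linear equation.

Now let $0\le\chi\in C_c^\infty(Q_8)$. We pass to the limit in the local energy identity for $v_j$. The convective term and the small part of the pressure disappear, and we get
$$
\lim\int\chi\,S_j(Dv_j):Dv_j
=\int\Bigl[\frac{|\hat v|^2}2\partial_s\chi+(\hat\pi\hat v-\Sigma\hat v)\cdot\nabla\chi\Bigr]
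=\int\chi\,\Sigma:D\hat v.
$$
Since $S_j(D\hat v)\to\hat S(D\hat v)$ in $L^{p'}$, it follows that
$$\int\chi\,(S_j(Dv_j)-S_j(D\hat v)):(Dv_j-D\hat v)\to0.$$
By (\ref{hyp}), (\ref{V}), (\ref{Vinv}) and Korn's inequality, $\nabla v_j\to\nabla\hat v$ in $L^p(Q_7)$. Thus $\Sigma=\hat S(D\hat v)$ on $Q_7$. Case (A) of Lemma \ref{second}, with $R=6$, bounds $\nabla\hat v$ in $L^3(Q_6)$. The claim is proved.

\medskip
\noindent{\bf Step 4: Passing to the next scale.} Let $(s_*,y_*)\in Q_5$, and let $y(s)$ be the trajectory of $X_{k+1}$ through this point. Its frame of level $k+1$ covers the time interval
$$J=(s_*-10\theta^\beta,\ s_*+10\theta^\beta).$$
For small $\theta$ we have $J\subset(-6,6)$. By (i), $B_{1/2}(y(s))\subset B_6$ for $s\in J$. The two integrals in (\ref{good}) for the new frame are at most
$$
A_1=\theta^{\beta(q-1)}\int_JG_\theta(s,y(s))^q\,ds,\qquad
A_2=\theta^\beta\int_J\Pi_\theta(s,y(s))\,ds.
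$$

Put $\omega(s)=\|\nabla\hat v(s)\|_{L^3(B_6)}$. We treat separately the radii above and below $1/2$. For $\Pi_\theta$ we use (\ref{hess}) on the large scales and (\ref{incr}) on the small ones. This gives
\begin{eqnarray*}
G_\theta(s,y(s))&\le&CG+C\theta^{-1}\omega+C\theta^{-3/q}\|\nabla v-\nabla\hat v\|_{L^q(B_6)},\\
\Pi_\theta(s,y(s))&\le&C(1+\Pi)+C\theta^{-2}\omega^2+C\theta^{-5}\|v-\hat v\|^2_{L^2(B_6)}.
\end{eqnarray*}
By H\"older's inequality, $\int_J\omega^j\le C\theta^{\beta(1-j/3)}$ for $0<j\le3$. Therefore
\begin{eqnarray*}
A_1&\le&C\theta^{\beta(q-1)}+C\theta^{q(2\beta/3-1)}+C\theta^{-3}\eta^q,\\
A_2&\le&C\theta^\beta+C\theta^{2(2\beta/3-1)}+C\theta^{-5}\eta^2.
\end{eqnarray*}
Here $C$ does not depend on $\theta$, and $\beta>5/3$. We fix $\theta$, and then $\eta$, so that $A_1\le1$ and $A_2\le1$. We then take $\eps$ small enough for (i) and for (\ref{approx}). This proves (ii).

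\medskip
\noindent{\bf Step 5: Second derivatives.} By repeated use of (ii), every $(s,y)\in Q_5$ is good at all levels $k+j$ with $j\ge1$. Apply (\ref{NK}) at the center of each of these frames. We get $m_\sigma(s,y)\le K\theta^{-j\beta}$ for $\sigma\ge\theta^j$. Hence
$$m_\sigma(s,y)\le K\theta^{-\beta}\sigma^{-\beta}\qquad\mbox{for }0<\sigma\le1.$$
So the hypotheses of case (B) of Lemma \ref{second} hold with $R=3$, and with a constant $M$ independent of $\eps$. We reduce $\eps$ one last time, and (iii) follows.\qed

\section{From local to global}

The numbers $K,\theta,\eps$ are now fixed.

\medskip
\noindent{\bf The estimate for (\ref{NSa}).} We first prove (\ref{est}) for a strong solution of (\ref{NSa}) on $(0,2T)$ with $\|u(t)\|^2_{L^2}\le E$. The constant will not depend on $a$. We have $S(A):A\ge c|A|^p-C$. So the energy identity, Korn's inequality and the maximal theorem give
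$$\int_0^{2T}\!\!\int_{\T^3}F^p\,dx\,dt\le C(E+T).$$
Let $k_0\ge2$ be the smallest integer with $\lambda_{k_0-2}\ge40/t_0$. Then $\lambda_{k_0}\le C/t_0$. For $k\ge k_0-2$, let
$$\BB_k=\{(t,x):\ t_0/2<t<3T/2,\ x\in\BB_k(t)\}.$$
All the frames involved lie within the time interval $(0,2T)$. Lemma \ref{count} gives
\begin{equation}\label{sum}
\sup_{t_0<t<T}\sum_{k\ge k_0-2}\lambda_k^{p-1}|\BB_k(t)|+\sum_{k\ge k_0-2}\lambda_k^p|\BB_k|\le C(E+T).
\end{equation}

For $k\ge k_0$, let $E_k$ be the set of points of $(t_0,T)\times\T^3$ whose first good level, starting from $k_0$, is $k$. By (\ref{sum}), these sets cover almost all of every time slice. For $k>k_0$ we have $E_k\subset\BB_{k-1}$, and we claim that
\begin{equation}\label{cover}
\int_{E_k}|\nabla V(Du)|^2\le C\lambda_k^3|\BB_{k-2}|,\qquad
\int_{E_k(t)}|\nabla u(t)|^2\le C\lambda_k^2|\BB_{k-2}(t)|.
\end{equation}

Let $f=|\nabla V(Du)|^2\one_{E_k}$. Denote by $\bar f(t',x')$ the average of $f$ over the cylinder $Q_1$ of the frame of level $k$ at $(t',x')$. Since $X_k$ preserves volume, $\iint\bar f=\iint f$. Suppose that $\bar f(t',x')\neq0$. Then this cylinder contains a point $(t,x)\in E_k$, and we draw two consequences.

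First, $(t,x)$ is good at level $k$. By Proposition \ref{local}(i), the cylinder lies in the set $Q_3$ of the frame at $(t,x)$. By (iii) and scaling,
$$\bar f(t',x')\le C\lambda_k^pr_k^{-2}\le C\lambda_k^3.$$

Second, $(t',x')\in\BB_{k-2}$. Indeed, suppose that it is good at level $k-2$. By (i), the point $(t,x)$ lies in the set $Q_2$ of the frame of level $k-2$ at $(t',x')$. By (ii), $(t,x)$ is then good at level $k-1$. This contradicts the definition of $E_k$.

The first inequality in (\ref{cover}) follows. The second is proved in the same way, with averages over balls of radius $r_k$ at the fixed time $t$. For $k=k_0$, the first consequence alone gives (\ref{cover}) with $CT$ in place of $|\BB_{k-2}|$, and $1$ in place of $|\BB_{k-2}(t)|$.

Since $2p/3<2$ and $p-1<2$, H\"older's inequality gives, for $k>k_0$,
\begin{eqnarray*}
\int_{E_k}|\nabla V(Du)|^{2p/3}&\le&C\lambda_k^p\,(|\BB_{k-1}|+|\BB_{k-2}|),\\
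\int_{E_k(t)}|\nabla u(t)|^{p-1}&\le&C\lambda_k^{p-1}(|\BB_{k-1}(t)|+|\BB_{k-2}(t)|).
\end{eqnarray*}
The level $k_0$ contributes at most $C(Tt_0^{-p}+t_0^{1-p})\le CTt_0^{-p}$. Summing in $k$ and using (\ref{sum}), we obtain (\ref{est}).

\medskip
\noindent{\bf Proof of Theorem \ref{main}(a).} Let $t_0<T'<T$. By weak continuity, $u(T')\in W^{1,2}$. We continue $u$ after $T'$ by Lemma \ref{exist} with $n=0$. This gives a strong solution of (\ref{NSa}) on $(0,\infty)$, with $a=\one_{(0,T')}$ and with energy at most $E$. So (\ref{est}) holds on $(t_0,T')$, and we let $T'\to T$.

\medskip
\noindent{\bf Proof of Theorem \ref{main}(b).} Choose divergence free $u^0_n\in W^{1,2}$ with $u_n^0\to u^0$ in $L^2$ and $\|u_n^0\|_{L^2}\le\|u^0\|_{L^2}$. Let $u_n$ and $a_n$ be given by Lemma \ref{exist}.

On bounded time intervals, the $u_n$ are bounded in $L^\infty(L^2)\cap L^p(W^{1,p})$, hence in $L^{5p/3}$. They satisfy (\ref{est}) uniformly in $n$. The bound in $L^p(W^{1,p})$ shows that $a_n\to1$ in measure. By the Aubin--Lions lemma, a subsequence converges to some $u$ in $L^2_{t,x}$, and weakly in $L^2_x$ at every time.

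Since $2/p<2p/3$, the estimates (\ref{est}) and (\ref{Vinv}) give
$$
\|Du_n(\cdot,\cdot+h)-Du_n\|_{L^1((t_0,T)\times\T^3)}\le C\eta+C_\eta|h|^{2/p},
$$
with constants depending on $E,t_0,T$ but not on $n$. It follows that $Du_n\to Du$ in $L^1$ and, along a subsequence, almost everywhere. So $S(Du_n)\rightharpoonup S(Du)$ in $L^{p'}$, and $u$ is a weak solution of (\ref{NS}) with initial value $u^0$. The energy inequality follows from Fatou's lemma.

As $2p/3>1$, the bound on $\nabla V(Du)$ passes to the weak limit. Finally, Korn's inequality and interpolation give $\nabla u_n\to\nabla u$ in $L^q_{t,x}$, hence almost everywhere along a subsequence. Fatou's lemma then gives the bound on $\int|\nabla u|^{p-1}dx$ for almost every time.\qed

\end{document}
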